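\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\begin{document}

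\title[Absence of full many-body localization]{Absence of full many-body localization for random exponential interactions in dimension $d\geq2$ and for random power-law interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study disordered spin systems on $\Z^d$, such as the random transverse-field Ising model and the random-field Heisenberg model, to which independent random Ising couplings of size $K(x-y)$ are added. Such a system is fully many-body localized if it is diagonalized by unitaries that turn the spins into quasi-local integrals of motion, and these converge in norm, at a polynomial rate, as the volume grows. We prove that this is impossible whenever $K(x)\geq K_0\exp(-K_1|x|^b)$ for some $b<d$. The disorder may be arbitrarily strong and the added couplings arbitrarily weak. The result covers exponentially decaying couplings in every dimension $d\geq2$, and summable power laws with any exponent in every dimension. For these models it confirms the instability of the l-bit picture predicted by Chandran et al.\ and by De Roeck and Huveneers. No assumption on thermalization or on level statistics is made. The proof isolates the effect of individual long bonds: one bond forces a gap between two transition energies, while many bonds together allow distant spins to close that gap. We do not treat strictly finite-range models, and we do not prove thermalization.
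\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

This article concerns disordered quantum spin systems whose interaction has a \emph{random tail}. On a finite box $\Lambda\subset\Z^d$ the Hamiltonian is
\begin{equation}\label{eq:H}
H_\Lambda=H^0_\Lambda+\sum_{\{x,y\}\subset\Lambda}J_{xy}Z_xZ_y ,
\end{equation}
acting on $(\mathbb C^2)^{\otimes\Lambda}$. Here $X_x,Y_x,Z_x$ are the Pauli matrices at $x$, the operator $H_\Lambda^0$ is a nearest-neighbor Hamiltonian, and the $J_{xy}$ are independent random variables of size $K(x-y)$. We show that \eqref{eq:H} is not fully many-body localized, at any strength of the disorder, if $K$ decays no faster than $\exp(-|x|^b)$ for some $b<d$.

Many-body localization (MBL) was proposed in \cite{GMP,BAA} as the interacting counterpart of Anderson localization. Its standard description, due to Serbyn, Papi\'c and Abanin \cite{SPA} and to Huse, Nandkishore and Oganesyan \cite{HNO}, is that a quasi-local unitary maps the spins to a complete set of commuting conserved quantities, the \emph{l-bits}. For the strongly disordered transverse-field Ising chain, Imbrie \cite{Imbrie} constructed such a unitary under an assumption on the level spacings. De Roeck, Giacomin, Huveneers and Prosniak \cite{DGHP} carried out a construction without that assumption on rare stretches of the chain, and excluded normal heat conduction. Elgart and Klein \cite{EK} proved localization in fixed energy intervals for the random XXZ chain. All these results concern short-range interactions in one dimension.

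Whether the l-bit picture survives in higher dimensions, or with slowly decaying interactions, has been debated since its introduction. Signatures of localization were reported in two dimensions, both experimentally \cite{Choi} and numerically \cite{Wahl}. For interactions decaying as $|x|^{-\alpha}$, the resonance counting of Burin \cite{Burin} and Yao et al.\ \cite{Yao} predicts delocalization for $\alpha<2d$ and leaves room for localization when $\alpha>2d$. On the other side, Chandran, Pal, Laumann and Scardicchio \cite{CPLS} argued that exact l-bits are unstable when $d\geq2$. De Roeck and Huveneers \cite{DH} argued that rare thermal regions destroy MBL when $d\geq 2$, and also when $d=1$ if the interaction decays subexponentially; see \cite{DI} for a discussion. These instability arguments are heuristic, and they model part of the system as a thermal bath. We are not aware of a proof that l-bits fail to exist at arbitrarily strong disorder in either setting.

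The one-particle theory is much better understood. For hopping of size $|x|^{-\alpha}$ with $\alpha>d$, the spectrum is pure point at strong disorder \cite{AM}; see \cite{JS} for a recent sharpening. Hislop, Matos and Rojas-Molina \cite{HMR} showed that, for $\alpha>2d$, dynamical localization nevertheless fails. Their key observation is that the direct jump between two distant sites dominates the other contributions to the Green's function, and therefore gives a lower bound on it. The present paper carries this observation over to interacting systems.

\subsection{Basic definitions and assumptions}

We write $|x|$ for the maximum norm and $Q_r(x)=\{y\in\Z^d:|y-x|\leq r\}$. A \emph{box} is a product of $d$ finite intervals of integers. The two terms in \eqref{eq:H} satisfy the following hypotheses.

\begin{hypothesis}\label{hyp:short}
With $\langle x,y\rangle$ running over nearest-neighbor edges,
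\[
H^0_\Lambda=\sum_{x\in\Lambda}(h_xZ_x+\Gamma_xX_x)
+\sum_{\langle x,y\rangle\subset\Lambda}\big(J^z_{xy}Z_xZ_y+J^\perp_{xy}(X_xX_y+Y_xY_y)\big).
\]
The pairs $(h_x,\Gamma_x)$ are bounded and i.i.d., the pairs $(J^z_{xy},J^\perp_{xy})$ are bounded and i.i.d., and the two families are independent. Constants are allowed. Either $\Gamma_x\neq0$ almost surely, or $J^\perp_{xy}\neq0$ almost surely.
\end{hypothesis}

The case $J^\perp=0$ is the model of \cite{Imbrie}, placed on $\Z^d$. The case $\Gamma=0$ contains the random-field XXZ and Heisenberg models. The last condition in Hypothesis \ref{hyp:short} excludes classical Hamiltonians, for which the $Z_x$ are conserved.

\begin{hypothesis}\label{hyp:tail}
We have $J_{xy}=K(x-y)\xi_{xy}$. The variables $\xi_{xy}$, indexed by unordered pairs of distinct sites, are i.i.d.\ and independent of $H^0$. They take values in $[-1,1]$ and have there a density $\rho$ with $0<\rho_-\leq\rho\leq\rho_+<\infty$. The function $K$ on $\Z^d\setminus\{0\}$ is even and summable, and
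\begin{equation}\label{eq:K}
K(x)\geq K_0\exp(-K_1|x|^b)
\end{equation}
for some $K_0,K_1>0$ and some $0<b<d$.
\end{hypothesis}

The collection of all random coefficients is the \emph{environment} $\omega$. Its law is $\PP$ and the expectation is $\E$. For $\sigma\in\{\pm1\}^\Lambda$, let $|\sigma\rangle$ be the standard basis vector with $Z_x|\sigma\rangle=\sigma_x|\sigma\rangle$. We write $\sigma^T$ for $\sigma$ with the spins in $T$ reversed, $\Av_\sigma$ for the uniform average over $\sigma$, and $\tr$ for the normalized trace.

\begin{defn}[Full many-body localization]\label{def:mbl}
Let $p>d$. The system is \emph{fully many-body localized with exponent $p$} if there are unitaries $U_\Lambda$ on $(\mathbb C^2)^{\otimes\Lambda}$, one for each box, which depend measurably on the coefficients of $H_\Lambda$, are covariant under translations, and have the following properties.
\begin{itemize}
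\item[(L1)] The vectors $\psi_\sigma=U_\Lambda|\sigma\rangle$ are eigenvectors of $H_\Lambda$.
\item[(L2)] There is $C<\infty$ such that for all boxes $Q\subsetneq\Lambda$, all $z\in Q$ and $B_z\in\{X_z,Z_z\}$,
\begin{equation}\label{eq:L2}
\E\,\norm{U_\Lambda B_zU_\Lambda^*-U_QB_zU_Q^*}\leq C\dist(z,\Lambda\setminus Q)^{-p}.
\end{equation}
\item[(L3)] Along the boxes $\Lambda=Q_L(0)$, we have
$\limsup_{L\to\infty}\E\Av_\sigma\langle\psi_\sigma,Z_0\psi_\sigma\rangle^2>0$.
\end{itemize}
\end{defn}

The operators $\tau_z=U_\Lambda Z_zU_\Lambda^*$ are the l-bits, and (L1) says that they are conserved. Condition (L2) says that an l-bit, and the operator that flips it, can be approximated by diagonalizing a box around $z$. Since it is a bound in expectation, it allows rare resonant regions of all sizes. Condition (L3) says that the physical spins keep some memory of their initial value; the $\tau_z$ need not be close to the $Z_z$. The definition is modeled on the construction in \cite{Imbrie}, where the rotations at each scale are built from nearby couplings, and resonant regions of size $r$ have probability smaller than any power of $r$.

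\subsection{Background: Long jumps, level repulsion and spectator spins}

Take two distant spins $x,x'$, and consider the process that excites one of them and de-excites the other. The bond between them gives this process an amplitude of order $K(x-x')$. For one particle, the two energies match to this precision with probability of order $K(x-x')$. These probabilities are summable, and localization survives.

In an interacting system the mismatch also depends on the other spins, which we call \emph{spectators}. By \eqref{eq:K}, at least a constant times $n^{d/b}$ spectators are coupled to $x$ with strength of order $2^{-n}$ or more. If $b<d$, this is far more than the $n$ bits needed to adjust an energy to precision $2^{-n}$. One therefore expects that \emph{some} spectator configuration is resonant, with a probability that does not decay with $|x-x'|$. The condition $b<d$ is the familiar comparison of the coupling at distance $r$ with the level spacing $2^{-r^d}$, which underlies \cite{CPLS,DH}. The shifting of transition energies by other spins is known as spectral diffusion, and its role in MBL was stressed in \cite{GMPB}.

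To make this rigorous one must control exact many-body energies to exponential precision. The interactions mediated by $H^0$ are unknown, and they may be far larger than the tail. Following the idea of \cite[Section 4]{HMR}, we separate the contribution of the direct long bond from everything else. The self-avoiding walk expansion used there is not available here. Instead we resample long bonds and compare the two resulting Hamiltonians. By (L2), the change is given by first-order perturbation theory, with an error that is small \emph{relative to the resampled bonds}.

The rest of the argument averages a Fourier transform over the couplings. This step is in the spirit of the parameter averaging used for Bernoulli convolutions \cite{PS}, and of the smoothing by many weak distant sources in \cite{JW,Chulaevsky}.

\subsection{Main results: Absence of full many-body localization}

\begin{thm}\label{thm:main}
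Assume Hypotheses \ref{hyp:short} and \ref{hyp:tail}, and set
\[
p_0=d+\frac{2bd}{d-b}.
\]
Then the system \eqref{eq:H} is not fully many-body localized with any exponent $p>p_0$.

If, in addition, $\PP(h_0\neq0)>0$ and $p>\max\{p_0,2d\}$, then no covariant family $(U_\Lambda)$ satisfies even \textup{(L1)} and \textup{(L2)}.
\end{thm}

The theorem has no condition on the size of $K_0$, or on the strength of the fields $h_x$. The main cases are the following.

\begin{cor}\label{cor:cases}
Let $H^0$ satisfy Hypothesis \ref{hyp:short}, let the $\xi_{xy}$ be as in Hypothesis \ref{hyp:tail}, and let $\lambda>0$. Full many-body localization with exponent $p$ fails in each of these settings:
\begin{itemize}
\item[i)] $d\geq2$, $K(x)=\lambda e^{-\gamma|x|}$ with any $\gamma>0$, and $p>d+\frac{2d}{d-1}$;
\item[ii)] $d\geq1$, $K(x)=\lambda|x|^{-\alpha}$ with any $\alpha>d$, and $p>d$;
\item[iii)] $d=1$, $K(x)=\lambda e^{-|x|^b}$ with any $0<b<1$, and $p>\frac{1+b}{1-b}$.
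\end{itemize}
\end{cor}

In case i), arbitrarily small two-body perturbations with arbitrarily fast exponential decay exclude full MBL. Hence, for the models of Hypothesis \ref{hyp:short} in $d\geq2$, full MBL is not a stable phase among exponentially decaying interactions. In case ii), counting two-spin resonances without spectators suggests \eqref{eq:L2} with $p$ close to $\alpha-d$, which is a summable rate when $\alpha>2d$. The corollary shows that no rate $p>d$ holds, however large $\alpha$ is. The range $b<d$ stops exactly short of exponential decay in one dimension, where localization is expected.

\begin{rem}\label{rem:scope}
We record what is not proved here.
\begin{enumerate}
\item The independent random tail is essential to the argument. The question remains open for strictly finite-range models in $d\geq2$, and for deterministic tails.
\item Like the l-bit picture itself, the theorem concerns \emph{all} eigenstates, because \eqref{eq:L2} involves the operator norm. The resonant states that we use form a small fraction of the spectrum. We do not prove thermalization or transport, and we do not exclude approximate l-bits of the kind proposed in \cite{CPLS}.
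\item We use (L2) both as locality in space and as locality in the disorder. We do not exclude quasi-local diagonalizations that lack any consistency between different volumes.
\end{enumerate}
\end{rem}

\subsection{Outline}

The proof is by contradiction. In Section \ref{sec:upper} we derive locality and stability bounds from Definition \ref{def:mbl}, and we select a local transition that can be both driven and detuned by Ising couplings. In Section \ref{sec:reg} we show that the distribution of the energy mismatch between two copies of this transition is regular down to arbitrarily small scales. Section \ref{sec:lower} contains two lower bounds: one on the mass of this distribution near zero, and one on the size of a gap at zero. In Section \ref{sec:proof} we show that these three statements are incompatible.

\section{Upper bounds for the dressed spins and the eigenvectors}\label{sec:upper}

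Throughout Sections \ref{sec:upper}--\ref{sec:lower} we assume Hypotheses \ref{hyp:short} and \ref{hyp:tail}, and we fix a covariant family $(U_\Lambda)$ satisfying (L1) and (L2) with $p>d$. From Section \ref{subsec:transition} on we also assume (L3). Constants $C$ never depend on the boxes, the sites or the scales under discussion.

For an operator $O$ supported in $\Lambda$ we set
\[
\wt O^\Lambda=U_\Lambda^*OU_\Lambda,\qquad
g_u^\Lambda(\sigma)=\langle\sigma|\wt Z_u^\Lambda|\sigma\rangle .
\]
We identify a function of $\sigma$ with the corresponding diagonal operator. Note that $|g^\Lambda_u|\leq1$ and $\Av_\sigma g_u^\Lambda=\tr Z_u=0$. The eigenvalue of $\psi_\sigma$ is denoted by $E(\sigma)$, and the projection onto $\psi_\sigma$ by $P_\sigma$.

\subsection{Locality of the physical spins in the l-bit basis}

We use a standard averaging device \cite{BHV}. For a finite set $T$, let $\Pi_T(O)$ be the average of $WOW^*$ over the Pauli strings $W$ supported in $T$. This operator has norm at most $\norm O$ and acts as the identity on the spins in $T$. Each string is, up to a phase, a product of distinct operators $X_z,Z_z$. Hence
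\begin{equation}\label{eq:twirl}
\norm{O-\Pi_T(O)}\leq\sum_{z\in T}\big(\norm{[O,X_z]}+\norm{[O,Z_z]}\big).
\end{equation}

\begin{lem}\label{lem:inverse}
Let $Q\subsetneq\Lambda$ be boxes, let $u\in Q$, and let $O$ be a Pauli matrix at $u$. Then
\[
\E\,\norm{\wt O^\Lambda-\wt O^Q}\leq C\dist(u,\Lambda\setminus Q)^{d-p}.
\]
\end{lem}

\begin{proof}
1. Put $R=\dist(u,\Lambda\setminus Q)$, $T=\{z\in Q:|z-u|\geq R/2\}$ and $T'=Q\setminus T$. For $z\in T$, the box $Q^z=Q\cap Q_{|z-u|-1}(z)$ does not contain $u$. So $O$ commutes with $U_{Q^z}B_zU_{Q^z}^*$, and \eqref{eq:L2} gives
\[
\E\,\norm{[\wt O^Q,B_z]}=\E\,\norm{[O,U_QB_zU_Q^*]}\leq C|z-u|^{-p}.
\]
By \eqref{eq:twirl}, the operator $O'=\Pi_T(\wt O^Q)$, which is supported in $T'$, satisfies $\E\norm{\wt O^Q-O'}\leq CR^{d-p}$.

\smallskip\noindent
2. Let $W=U_\Lambda^*U_Q$, so that $\wt O^\Lambda=W\wt O^QW^*$. For $z\in T'$ we have $\dist(z,\Lambda\setminus Q)\geq R/2$, and therefore
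\[
\E\,\norm{[W,B_z]}=\E\,\norm{U_QB_zU_Q^*-U_\Lambda B_zU_\Lambda^*}\leq CR^{-p}.
\]
By \eqref{eq:twirl}, $\E\norm{W-\Pi_{T'}(W)}\leq CR^{d-p}$. Since $\Pi_{T'}(W)$ commutes with $O'$,
\[
\norm{\wt O^\Lambda-\wt O^Q}\leq2\norm{\wt O^Q-O'}+2\norm{W-\Pi_{T'}(W)},
\]
and the lemma follows.
\end{proof}

The next lemma reduces the second assertion of Theorem \ref{thm:main} to the first.

\begin{lem}\label{lem:memory}
If $p>2d$ and $\PP(h_0\neq0)>0$, then \textup{(L3)} holds.
\end{lem}

\begin{proof}
Write $H_\Lambda=\sum_jc_jO_j$, where the $O_j$ are Pauli strings on one or two sites. The sum of $|c_j|$ over the strings containing a given site is bounded by a deterministic constant. Since $U_\Lambda^*H_\Lambda U_\Lambda$ is diagonal,
\begin{equation}\label{eq:h0}
h_0=\tr(Z_0H_\Lambda)=\sum_jc_j\tr\big(g_0^\Lambda\,\wt O_j^\Lambda\big).
\end{equation}
Let $R_j$ be the largest distance from the origin to a site of $O_j$, and suppose $R_j\geq8$. The origin and the sites of $O_j$ can be split into two groups at distance at least $R_j/2$ from each other, in such a way that one group carries only one of the factors in the trace. Replace $g_0^\Lambda$ and each dressed Pauli matrix by its version in the box $\Lambda\cap Q_{R_j/8}(\cdot)$ around its site. The trace then factorizes, and the isolated factor is traceless. So Lemma \ref{lem:inverse} gives
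\[
\E\,\big|\tr\big(g_0^\Lambda\wt O_j^\Lambda\big)\big|\leq C(1+R_j)^{d-p}.
\]
As $p>2d$, the sum in \eqref{eq:h0} converges in $L^1(\PP)$ uniformly in $\Lambda$. If (L3) failed, each term would tend to zero in $L^1(\PP)$ along $\Lambda=Q_L(0)$. This would give $h_0=0$ almost surely.
\end{proof}

\subsection{The effect of changing long bonds}

\begin{lem}\label{lem:stab}
Let $x\in\Lambda$ and $R\geq1$. Let $\omega,\omega'$ be two random environments, each with law $\PP$, which agree except possibly in the variables $\xi_{xy}$ with $|x-y|\geq R$. Then
\[
\eta:=\max_\sigma\norm{P_\sigma(\omega)-P_\sigma(\omega')}
\qquad\text{satisfies}\qquad \E\,\eta\leq CR^{d-p}.
\]
\end{lem}

\begin{proof}
For $z\in\Lambda$ put $r=\max\{|z-x|,\lceil R/2\rceil\}-1$ and $Q^z=\Lambda\cap Q_r(z)$. Either $x\notin Q^z$, or $Q^z$ has diameter less than $R$. In both cases $Q^z$ contains none of the changed bonds, so $U_{Q^z}(\omega)=U_{Q^z}(\omega')$. Applying \eqref{eq:L2} in both environments, we get
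\[
\E\,\norm{\tau_z(\omega)-\tau_z(\omega')}\leq C\max\{|z-x|,R/2\}^{-p}.
\]
Since $P_\sigma=\prod_z\frac12(1+\sigma_z\tau_z)$, telescoping gives $\eta\leq\frac12\sum_z\norm{\tau_z(\omega)-\tau_z(\omega')}$. Summing over $z$ completes the proof.
\end{proof}

The following deterministic lemma isolates the direct contribution of a perturbation. It needs no spectral gap, and it involves only the two Hamiltonians being compared.

\begin{lem}\label{lem:first}
Let $H$ and $H'=H+V$ be Hermitian matrices with orthonormal eigenbases $(\psi_\sigma)$, $(\psi'_\sigma)$ and eigenvalues $E(\sigma)$, $E'(\sigma)$. Suppose that $\norm{P_\sigma-P'_\sigma}\leq\eta\leq\frac12$ for all $\sigma$. Then, for all $\sigma\neq\sigma'$,
\begin{align}
|E'(\sigma)-E(\sigma)-\langle\psi_\sigma,V\psi_\sigma\rangle|&\leq2\eta\norm V,\label{eq:diag}\\
|\langle\psi_\sigma,V\psi_{\sigma'}\rangle|&\leq2\eta\big(3\norm V+|E(\sigma)-E(\sigma')|\big).\label{eq:off}
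\end{align}
\end{lem}

\begin{proof}
After a change of phase, $\psi'_\sigma=c\psi_\sigma+\chi$ with $\chi\perp\psi_\sigma$, $\norm\chi\leq\eta$ and $c\geq\frac12$. For every $\sigma'$,
\[
\big(E'(\sigma)-E(\sigma')\big)\langle\psi'_\sigma,\psi_{\sigma'}\rangle
=\langle\psi'_\sigma,V\psi_{\sigma'}\rangle
=c\langle\psi_\sigma,V\psi_{\sigma'}\rangle+\langle\chi,V\psi_{\sigma'}\rangle .
\]
Taking $\sigma'=\sigma$ and dividing by $c$ gives \eqref{eq:diag}. In particular $|E'(\sigma)-E(\sigma)|\leq2\norm V$. For $\sigma'\neq\sigma$ we have $|\langle\psi'_\sigma,\psi_{\sigma'}\rangle|\leq\eta$, and \eqref{eq:off} follows.
\end{proof}

\subsection{A nondegenerate local transition}\label{subsec:transition}

From now on (L3) is assumed. Let $\mathfrak A$ be the norm closure of the local operators on $\Z^d$, and let $\Lambda_j=Q_{2^j}(0)$. By (L2) and Lemma \ref{lem:inverse}, almost surely $U_{\Lambda_j}OU_{\Lambda_j}^*$ and $U_{\Lambda_j}^*OU_{\Lambda_j}$ converge in norm for every Pauli matrix $O$, and hence for every $O\in\mathfrak A$. The two limits define a trace-preserving automorphism $\beta$ of $\mathfrak A$ and its inverse.

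For $O\in\mathfrak A$ and finite $T$, the matrix element $\langle\sigma^T|O|\sigma\rangle$ is a continuous function of $\sigma\in\{\pm1\}^{\Z^d}$, defined by approximation with local operators. These functions determine $O$. In particular, an element of $\mathfrak A$ that commutes with every $Z_w$ is diagonal. We set $\wt Z_w=\beta^{-1}(Z_w)$ and $g(\sigma)=\langle\sigma|\wt Z_0|\sigma\rangle$. By Lemma \ref{lem:inverse}, $\wt Z_w^{Q_L(0)}\to\wt Z_w$ in expected norm as $L\to\infty$. Thus (L3) says that $\E\Av_\sigma g^2>0$.

\begin{lem}\label{lem:nondeg}
There are a finite nonempty set $S\subset\Z^d$ and a site $w$ such that
\begin{equation}\label{eq:nondeg}
\langle\sigma^S|\wt Z_w|\sigma\rangle\,\big(g(\sigma^S)-g(\sigma)\big)\neq0
\end{equation}
on a set of pairs $(\omega,\sigma)$ of positive measure.
\end{lem}

\begin{proof}
1. Suppose not. By continuity, almost surely the left side of \eqref{eq:nondeg} vanishes for all $S$, $w$ and $\sigma$. These are the matrix elements of $[g,\wt Z_w]$. So $G=\beta(g)$ commutes with every $Z_w$, and is therefore a continuous function of $\sigma$.

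\smallskip\noindent
2. The operator $G$ is the norm limit of $G_j=U_{\Lambda_j}g_0^{\Lambda_j}U_{\Lambda_j}^*$, and $G_j$ commutes with $H_{\Lambda_j}$. Hence $\tr(G_j[H_{\Lambda_j},O])=0$ for local $O$ and large $j$. Since $K$ is summable, $[H_{\Lambda_j},O]$ converges in norm. It follows that $\tr(G[H_{\Lambda_j},O])\to0$.

Take $O=(\prod_{z\in T}X_z)F$, where $T$ is finite and nonempty and $F$ is a local function of $\sigma$. The function $H_T(\sigma)=\langle\sigma^T|H_{\Lambda_j}|\sigma\rangle$ is real, is invariant under $\sigma\mapsto\sigma^T$, and does not depend on $j$ for large $j$. The diagonal of $[H_{\Lambda_j},O]$ is $H_T(\sigma)(F(\sigma)-F(\sigma^T))$. We obtain
\[
\Av_\sigma H_T(\sigma)\big(G(\sigma)-G(\sigma^T)\big)F(\sigma)=0 .
\]
As $F$ is arbitrary, $G(\sigma)=G(\sigma^T)$ wherever $H_T(\sigma)\neq0$.

\smallskip\noindent
3. For $T=\{z\}$ we have $H_T=\Gamma_z$. For an edge $T=\{z,z'\}$ we have $H_T=2J^\perp_{zz'}\one_{\sigma_z\neq\sigma_{z'}}$. By Hypothesis \ref{hyp:short}, $G$ is thus invariant under all single spin flips, or under all transpositions of neighboring spins. Both groups have a dense orbit, so $G$ is constant. Its trace is $\tr Z_0=0$. Hence $g=0$ almost surely, which contradicts (L3).
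\end{proof}

We now fix the objects used in the rest of the paper. Let $S$ and $w$ be as in Lemma \ref{lem:nondeg}. Choose $\kappa,\theta\in(0,1)$ such that both factors in \eqref{eq:nondeg} have modulus at least $2\kappa$ on a set of measure at least $2\theta$, and such that $\E\Av_\sigma g^2\geq3\kappa^2$. Put
\[
\eps=\kappa^2/32,\qquad S_x=S+x .
\]
For an integer $\ell$ with $S\cup\{w\}\subset Q_\ell(0)$, define
\begin{gather*}
m_x(\sigma)=\langle\sigma^{S_x}|\wt Z_{x+w}^{Q_\ell(x)}|\sigma\rangle,\qquad
a_x(\sigma)=g_x^{Q_\ell(x)}(\sigma^{S_x})-g_x^{Q_\ell(x)}(\sigma),\\
\cA_x=\{\sigma:\ |m_x(\sigma)|\geq\kappa,\ |a_x(\sigma)|\geq\kappa\}.
\end{gather*}
These depend only on the coefficients and the spins in $Q_\ell(x)$. For a box $\Lambda\supset Q_\ell(x)$, let $\cN_x$ be the event
\[
\cN_x=\big\{\norm{\wt Z_u^\Lambda-\wt Z_u^{Q_\ell(x)}}\leq\eps\ \text{ for }u=x\text{ and }u=x+w\big\}.
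\]
By Lemma \ref{lem:inverse} and covariance, we can fix $\ell$ so large that, for all $x,y$, all $\Lambda\supset Q_\ell(x)$ and all $r\geq\ell$,
\begin{equation}\label{eq:ell}
\E\Av_\sigma\one_{\cA_x}\geq\theta,\qquad
\PP(\cN_x^c)\leq\frac\theta4,\qquad
\E\Av_\sigma\big(g_y^{Q_r(y)}\big)^2\geq2\kappa^2 .
\end{equation}

Finally, let $Q_\ell(x)$ and $Q_\ell(x')$ be disjoint and contained in $\Lambda$. The \emph{energy mismatch} and its distribution are
\begin{equation}\label{eq:nu}
f(\sigma)=E(\sigma^{S_x})-E(\sigma^{S_{x'}}),\qquad
\nu_{x,x'}=\Av_\sigma\,\one_{\cA_x\cap\cA_{x'}}(\sigma)\,\delta_{f(\sigma)} .
\end{equation}
The energies here are the exact eigenvalues of $H_\Lambda$. The random measure $\nu_{x,x'}$ has total mass at most one.

\section{Regularity of the distribution of the energy mismatch}\label{sec:reg}

In this section we assume $p>p_0$. We show that the spectators smooth out $\nu_{x,x'}$, uniformly in the pair $x,x'$.

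We use the convention $\hat\nu(t)=\int e^{-itu}\nu(du)$. Fix even real Schwartz functions $\varphi$ and $k$ such that
\begin{itemize}
\item $0\leq\hat\varphi\leq1$, $\hat\varphi=1$ on $[-1,1]$, and $\hat\varphi=0$ outside $[-2,2]$;
\item $k\geq0$, $k\geq1$ on $[-1,1]$, and $\hat k=0$ outside $[-1,1]$.
\end{itemize}
For $k$ one may take a multiple of the square of the Fourier transform of an even nonnegative bump function supported in $[-\frac12,\frac12]$. Put $\varphi_n(u)=2^n\varphi(2^nu)$ and $k_n(u)=2^nk(2^nu)$. Then $k_n=k_n*\varphi_n$. So every finite positive measure $\nu$ satisfies
\begin{equation}\label{eq:positivity}
2^n\nu([u-2^{-n},u+2^{-n}])\leq\nu*k_n(u)\leq\norm k_1\norm{\nu*\varphi_n}_\infty .
\end{equation}

\begin{thm}\label{thm:reg}
There are an integer $n_0$, a constant $C_1$ and a sequence $\Theta(n)\to0$ with the following property. Let $n_*\geq n_0$ and $x\in\Z^d$, and let $\Lambda$ contain a sufficiently large cube around $x$, whose radius depends only on $n_*$. Then, on an extension of the probability space, there is an event $\cG_x\subset\cN_x$ with $\PP(\cG_x^c)\leq\theta/2$ such that the following holds. For every $x'$ as in \eqref{eq:nu}, with $\nu=\nu_{x,x'}$, for all $n_0\leq n\leq n'\leq n_*$, and for every event $\cE\subset\cG_x$,
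\begin{align}
\E\big[\one_{\cE}\;\nu*k_n(0)\big]&\leq C_1\PP(\cE)^{1/2},\label{eq:ui}\\
\E\big[\one_{\cG_x}\,|\nu*k_n(0)-\nu*k_{n'}(0)|\big]&\leq\Theta(n).\label{eq:cauchy}
\end{align}
\end{thm}

The event $\cG_x$ does not depend on $x'$. This will matter in Section \ref{sec:lower}. The proof treats one dyadic energy scale at a time. We first linearize $f$ in a family of long bonds, and then average over these bonds.

\subsection{Resampling at the scale $2^{-n}$}\label{subsec:resample}

Define the constants
\begin{equation}\label{eq:q}
q=1-\frac{\rho_-}{\rho_+}\Big(1-\sup_{s\geq\kappa^2/4}\frac{|\sin s|}{s}\Big)<1,
\qquad q_1=1-(1-q)\frac{\kappa^2}{9}<1 .
\end{equation}
Choose an integer $A$ with $q_1^{A}\leq1/16$, and put $N_n=An$.

By \eqref{eq:K}, there is $c>0$ such that, with $R_n=cn^{1/b}$ and $n$ large, $K(y)\geq2^{-n}$ whenever $0<|y|\leq R_n$. Let $r_n=\lfloor c'n^{1/b-1/d}\rfloor$, which tends to infinity because $b<d$. If $c'$ is small, a volume count shows that for large $n$ there is a set
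\[
\cY_n\subset\{y:\ R_n/2\leq|y-x|\leq R_n\},\qquad|\cY_n|=N_n,
\]
for which the cubes $Q_{r_n}(y)$, $y\in\cY_n$, are pairwise disjoint. We take $n_0$ so large that all of this holds for $n\geq n_0$, together with $r_n\geq\ell$ and $r_n+\ell<R_n/2$. The cubes are then disjoint from $Q_\ell(x)$. We require $\Lambda\supset Q_{2R_{n_*}}(x)$. The condition $p>p_0$ is equivalent to $(p-d)(\frac1b-\frac1d)>2$. Hence
\begin{equation}\label{eq:sum}
\sum_{n\geq n_0}N_n\big(r_n^{d-p}+R_n^{d-p}\big)<\infty .
\end{equation}

For $y\in\cY_n$, divide the range $[-K(x-y),K(x-y)]$ of $J_{xy}$ into equal cells, of length between $2^{-n}$ and $2\cdot2^{-n}$. Let $\omega^n$ be obtained from $\omega$ by resampling each $J_{xy}$, $y\in\cY_n$, independently from its law conditioned on its cell. The pair $(\omega,\omega^n)$ is exchangeable. So $\omega^n$ has law $\PP$, and given $\omega^n$ the variables $J_{xy}=J_{xy}(\omega)$, $y\in\cY_n$, are independent and have these conditional laws. Each conditional law dominates $\rho_-/\rho_+$ times the uniform law on its cell. Therefore
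\begin{equation}\label{eq:char}
\big|\E[e^{isJ_{xy}}\mid\omega^n]\big|\leq q\qquad\text{if }|s|\geq2^n\kappa^2/2 .
\end{equation}

Let $\eta_n=\max_\sigma\norm{P_\sigma(\omega)-P_\sigma(\omega^n)}$. By Lemma \ref{lem:stab}, $\E\eta_n\leq CR_n^{d-p}$. We define $\cG_x$ as the event on which $\cN_x$ holds and
\begin{equation}\label{eq:good}
\sum_{n=n_0}^{n_*}N_n\eta_n\leq\eps,\qquad
\norm{\wt Z_y^\Lambda-\wt Z_y^{Q_{r_n}(y)}}\leq\eps\quad(y\in\cY_n,\ n_0\leq n\leq n_*).
\end{equation}
Here the dressed operators are those of $\omega$. By Markov's inequality, Lemma \ref{lem:inverse}, \eqref{eq:ell} and \eqref{eq:sum}, we can fix $n_0$ so large that $\PP(\cG_x^c)\leq\theta/2$ for all $n_*$ and $\Lambda$. From now on constants may depend on $n_0$.

Fix $x'$ and $n_0\leq n\leq n_*$. A superscript $n$ indicates evaluation in the environment $\omega^n$. For $y\in\cY_n$, define the slopes and the linearized mismatch by
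\begin{align*}
s_y(\sigma)&=\big\langle\psi^n_{\sigma^{S_x}},Z_xZ_y\psi^n_{\sigma^{S_x}}\big\rangle
-\big\langle\psi^n_{\sigma^{S_{x'}}},Z_xZ_y\psi^n_{\sigma^{S_{x'}}}\big\rangle,\\
f^{\rm lin}_n(\sigma)&=f^n(\sigma)+\sum_{y\in\cY_n}(J_{xy}-J^n_{xy})\,s_y(\sigma).
\end{align*}
The two Hamiltonians differ by an operator of norm at most $2N_n2^{-n}$. So \eqref{eq:diag} gives
\begin{equation}\label{eq:linear}
\max_\sigma|f(\sigma)-f_n^{\rm lin}(\sigma)|\leq8N_n\eta_n2^{-n}\leq2^{-n}
\qquad\text{on }\cG_x .
\end{equation}
Let $\nu_n^{\rm lin}$ be defined as in \eqref{eq:nu}, with $f_n^{\rm lin}$ in place of $f$.

\subsection{Fourier decay for the linearized mismatch}

None of the resampled bonds lies inside $Q_\ell(x)$, $Q_\ell(x')$, or one of the cubes $Q_{r_n}(y)$. Hence $\cA_x$, $\cA_{x'}$, $a_x$ and the functions $\gamma_y:=g_y^{Q_{r_n}(y)}$ are the same for $\omega$ and $\omega^n$.

Let $\cY'_n$ be the set of $y\in\cY_n$ whose cube does not meet $Q_\ell(x')$. A cube of radius $r_n\geq\ell$ that meets $Q_\ell(x')$ contains one of its corners, so $|\cY_n'|\geq N_n-2^d$. Consider the event
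\[
\cB_n=\big\{|s_y(\sigma)-a_x(\sigma)\gamma_y(\sigma)|\leq8\eps\ \text{ for all }\sigma\text{ and all }y\in\cY'_n\big\},
\]
which is determined by $\omega^n$.

\begin{lem}\label{lem:fourier}
We have $\cG_x\subset\cB_n$. Moreover, for $|t|\geq2^n$,
\begin{equation}\label{eq:fourier}
\E\big[\one_{\cB_n}|\hat\nu_n^{\rm lin}(t)|^2\big]\leq C\,16^{-n}.
\end{equation}
\end{lem}

\begin{proof}
1. Assume $\cG_x$ and let $y\in\cY'_n$. Replacing $\psi^n$ by $\psi$ changes each of the two terms of $s_y$ by at most $2\eta_n\leq2\eps$. Next replace $\wt Z_x^\Lambda\wt Z_y^\Lambda$ by $\wt Z_x^{Q_\ell(x)}\wt Z_y^{Q_{r_n}(y)}$. This changes each term by at most $2\eps$. The three cubes around $x$, $x'$ and $y$ are disjoint, so the resulting difference equals $a_x(\sigma)\gamma_y(\sigma)$. This proves $\cG_x\subset\cB_n$.

\smallskip\noindent
2. Write $|\hat\nu^{\rm lin}_n(t)|^2$ as an average over two independent configurations $\sigma,\sigma'$, and integrate over the $J_{xy}$ given $\omega^n$. This gives
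\[
\E\big[|\hat\nu^{\rm lin}_n(t)|^2\,\big|\,\omega^n\big]
\leq\Av_{\sigma,\sigma'}\one_{\cA_x}(\sigma)\prod_{y\in\cY'_n}
\Big|\E\big[e^{itJ_{xy}(s_y(\sigma)-s_y(\sigma'))}\,\big|\,\omega^n\big]\Big| .
\]
Let $I_y$ be the indicator of the inequality
\[
|a_x(\sigma)\gamma_y(\sigma)-a_x(\sigma')\gamma_y(\sigma')|\geq\kappa^2 .
\]
On $\cB_n$, if $I_y=1$ then $|s_y(\sigma)-s_y(\sigma')|\geq\kappa^2-16\eps=\kappa^2/2$. By \eqref{eq:char}, the left side of \eqref{eq:fourier} is thus at most
\begin{equation}\label{eq:product}
\E\Av_{\sigma,\sigma'}\one_{\cA_x}(\sigma)\prod_{y\in\cY'_n}\big(1-(1-q)I_y\big).
\end{equation}

\smallskip\noindent
3. Condition on the coefficients and on both configurations in $Q_\ell(x)$, with $\sigma\in\cA_x$. The $I_y$ are then independent, because they depend on the coefficients and spins in disjoint cubes. To estimate one of them, fix also the environment and $\sigma'$. Since $|a_x(\sigma)|\geq\kappa$, we have $I_y=1$ whenever $|\gamma_y(\sigma)-v|\geq\kappa$, where $v=a_x(\sigma')\gamma_y(\sigma')/a_x(\sigma)$ is now a constant.

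If $|v|>2$, this always holds. If $|v|\leq2$, then $(\gamma_y-v)^2\leq9$, while $\Av_\sigma(\gamma_y-v)^2\geq\Av_\sigma\gamma_y^2$ because $\gamma_y$ has mean zero. In both cases,
\[
\Av_\sigma\one_{|\gamma_y-v|\geq\kappa}\geq\tfrac19\big(\Av_\sigma\gamma_y^2-\kappa^2\big).
\]
Averaging over the environment in $Q_{r_n}(y)$ and using \eqref{eq:ell}, we find that $I_y=1$ with conditional probability at least $\kappa^2/9$. So \eqref{eq:product} is at most $q_1^{N_n-2^d}\leq C\,16^{-n}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

\noindent
1. \textbf{One scale.} Let $\chi_n=\varphi_{n+1}-\varphi_n$. Its Fourier transform is bounded by one and supported in $2^n\leq|t|\leq2^{n+2}$. Put
\[
D_n=\norm{\nu*\varphi_n}_\infty,\qquad
\zeta_n=\one_{\cB_n}\norm{\nu_n^{\rm lin}*\chi_n}_\infty .
\]
Fourier inversion, Minkowski's inequality and \eqref{eq:fourier} give
\begin{equation}\label{eq:zeta}
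(\E\zeta_n^2)^{1/2}\leq C2^n4^{-n}=C2^{-n}.
\end{equation}
On $\cG_x$, by \eqref{eq:linear} and the mean value theorem,
\[
|\chi_n(u-f(\sigma))-\chi_n(u-f^{\rm lin}_n(\sigma))|
\leq CN_n\eta_n\,\frac{2^n}{(1+2^n|u-f(\sigma)|)^2}.
\]
We average over $\sigma\in\cA_x\cap\cA_{x'}$, divide the real line into intervals of length $2^{-n}$, and apply \eqref{eq:positivity} on each interval. The result is
\begin{equation}\label{eq:step}
\norm{\nu*\varphi_{n+1}-\nu*\varphi_n}_\infty\leq CN_n\eta_nD_n+\zeta_n
\qquad\text{on }\cG_x .
\end{equation}

\smallskip\noindent
2. \textbf{Uniform bound.} We have $D_{n_0}\leq2^{n_0}\norm\varphi_\infty$. By \eqref{eq:step}, $D_{n+1}\leq(1+CN_n\eta_n)D_n+\zeta_n$ on $\cG_x$. The first condition in \eqref{eq:good} now yields
\[
D_n\leq D:=C\Big(1+\sum_{j=n_0}^{n_*}\zeta_j\Big)\qquad\text{on }\cG_x,\quad n_0\leq n\leq n_* .
\]
By \eqref{eq:zeta}, $\E D^2\leq C$. Together with \eqref{eq:positivity} and the Cauchy--Schwarz inequality, this proves \eqref{eq:ui}.

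\smallskip\noindent
3. \textbf{Convergence.} Let $n_0\leq m\leq n\leq n_*$. Sum \eqref{eq:step} from $m$ to $n-1$. On $\cG_x$ the sum of the $N_j\eta_j$ is at most one, so it is bounded by its square root. The Cauchy--Schwarz inequality gives
\[
\E\big[\one_{\cG_x}\norm{\nu*\varphi_n-\nu*\varphi_m}_\infty\big]
\leq C\Big(\sum_{j\geq m}N_jR_j^{d-p}\Big)^{1/2}+C2^{-m}=:\Theta_0(m).
\]
By \eqref{eq:sum}, $\Theta_0(m)\to0$. Since $\varphi_m=\varphi_m*\varphi_{m+1}$, we also have $\norm{(\nu*\varphi_m)'}_\infty\leq C2^mD_m$. Using $\nu*k_n=(\nu*\varphi_n)*k_n$, we conclude that
\[
\E\big[\one_{\cG_x}\big|\nu*k_n(0)-\norm k_1\,\nu*\varphi_m(0)\big|\big]
\leq\norm k_1\Theta_0(m)+C2^{m-n}.
\]
Apply this bound at both $n$ and $n'$, with the same $m=\max\{n_0,\lfloor n/2\rfloor\}$. This proves \eqref{eq:cauchy}. \qed

\section{Lower bounds for resonances and for the level repulsion}\label{sec:lower}

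\subsection{A lower bound on the number of resonances}

The operator $Z_u$ commutes with the tail in \eqref{eq:H}. So there is a deterministic constant $C_0\geq1$ with $\norm{[H_\Lambda,Z_u]}\leq C_0$ for all $\Lambda$ and $u$. Put
\[
L=\frac{2C_0}{\kappa},\qquad c_*=\frac{\theta^2}{24L}.
\]
The point of the next proposition is that $c_*$ does not depend on $\delta$.

\begin{prop}\label{prop:many}
Let $0<\delta\leq1$ and $M\geq(c_*\delta)^{-1}$. Let the cubes $Q_\ell(x_1),\dots,Q_\ell(x_M)$ be pairwise disjoint and contained in $\Lambda$. Let $\cG_i\subset\cN_{x_i}$ be any events with $\PP(\cG_i^c)\leq\theta/2$. Then there are $i\neq j$ such that
\[
\E\big[\one_{\cG_i\cap\cG_j}\,\nu_{x_i,x_j}([-\delta,\delta])\big]\geq c_*\delta .
\]
\end{prop}

\begin{proof}
1. Given the environment and $\sigma$, let $I$ be the set of indices $i$ for which $\cG_i$ holds and $\sigma\in\cA_{x_i}$. By \eqref{eq:ell}, $\E\Av_\sigma|I|\geq\theta M/2$. For $i\in I$, write $\sigma_i=\sigma^{S_{x_i}}$ and $\Delta_i=E(\sigma_i)-E(\sigma)$. Then
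\[
|\Delta_i|\,|\langle\psi_{\sigma_i},Z_{x_i+w}\psi_\sigma\rangle|
=|\langle\psi_{\sigma_i},[H_\Lambda,Z_{x_i+w}]\psi_\sigma\rangle|\leq C_0 .
\]
The matrix element on the left has modulus at least $\kappa-\eps\geq\kappa/2$. Hence $|\Delta_i|\leq L$.

\smallskip\noindent
2. Cover $[-L,L]$ by at most $3L/\delta$ intervals of length $\delta$. By the Cauchy--Schwarz inequality, at least $|I|^2\delta/(3L)$ ordered pairs $(i,j)\in I^2$ satisfy $|\Delta_i-\Delta_j|\leq\delta$. At most $M$ of them have $i=j$. For $i\neq j$, the difference $\Delta_i-\Delta_j$ is exactly the mismatch $f(\sigma)$ of the pair $x_i,x_j$. Averaging and using Jensen's inequality, we obtain
\[
\sum_{i\neq j}\E\big[\one_{\cG_i\cap\cG_j}\nu_{x_i,x_j}([-\delta,\delta])\big]
\geq\frac{\theta^2M^2\delta}{12L}-M\geq c_*\delta M^2 .
\]
The sum has fewer than $M^2$ terms, and the claim follows.
\end{proof}

\subsection{The direct bond opens a gap}

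The next estimate is the many-body counterpart of the one-jump lower bound of \cite{HMR}. Whatever the other contributions to the transition amplitude are, they cannot cancel the direct bond for most values of that bond.

\begin{prop}\label{prop:gap}
Let $x,x'$ be as in \eqref{eq:nu}. For every $\delta>0$,
\[
\PP\Big(\cN_x\cap\cN_{x'}\cap\big\{\nu_{x,x'}((-\delta,\delta))>0\big\}\Big)
\leq C|x-x'|^{d-p}+\frac{2\rho_+\delta}{K(x-x')}.
\]
\end{prop}

\begin{proof}
1. Put $u=x+w$ and $u'=x'+w$. Let $\omega'$ be obtained from $\omega$ by resampling $J_{uu'}$ independently. The Hamiltonian changes by $V=sZ_uZ_{u'}$, where $s=J_{uu'}(\omega')-J_{uu'}(\omega)$. With $\eta$ as in Lemma \ref{lem:stab}, we have
\[
\PP(\eta>\eps)\leq C|x-x'|^{d-p},\qquad
\PP(|s|<\delta)\leq\frac{2\rho_+\delta}{K(x-x')}.
\]
It suffices to show that $\nu_{x,x'}((-\delta,\delta))=0$ when $\cN_x\cap\cN_{x'}$ holds, $\eta\leq\eps$ and $|s|\geq\delta$.

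\smallskip\noindent
2. Let $\sigma\in\cA_x\cap\cA_{x'}$. The two cubes are disjoint, so
\[
\langle\sigma^{S_{x'}}|\wt Z_u^{Q_\ell(x)}\wt Z_{u'}^{Q_\ell(x')}|\sigma^{S_x}\rangle
=\overline{m_x(\sigma)}\,m_{x'}(\sigma).
\]
On $\cN_x\cap\cN_{x'}$ it follows that
\[
\big|\langle\psi_{\sigma^{S_{x'}}},V\psi_{\sigma^{S_x}}\rangle\big|
\geq|s|(\kappa^2-2\eps)\geq\tfrac12\kappa^2|s| .
\]
By \eqref{eq:off}, the same quantity is at most $\frac1{16}\kappa^2(3|s|+|f(\sigma)|)$. Hence $|f(\sigma)|\geq5|s|\geq\delta$.
\end{proof}

\section{The absence of full many-body localization}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:memory}, the second assertion follows from the first. Suppose that the system is fully many-body localized with an exponent $p>p_0$. Let $n_0$, $C_1$ and $\Theta$ be as in Theorem \ref{thm:reg}.

\smallskip\noindent
1. \textbf{Choice of parameters.} We make the following choices, in this order.
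\begin{itemize}
\item Choose $n_1\geq n_0$ with $\Theta(n_1)\leq c_*/4$, and an integer $M\geq2^{n_1}/c_*$.
\item Choose sites $x_1,\dots,x_M$ very far apart, with disjoint cubes $Q_\ell(x_i)$, and then $\delta>0$ very small. We do this so that the bound in Proposition \ref{prop:gap} is at most $(c_*/4C_1)^2$ for every pair of these sites.
\item Choose $n_*\geq n_1$ with $\sup_{|u|\geq\delta}k_{n_*}(u)\leq c_*/4$. This is possible because $k$ is a Schwartz function.
\item Choose a box $\Lambda$ so large that Theorem \ref{thm:reg} applies to every $x_i$.
\end{itemize}
The events $\cG_{x_1},\dots,\cG_{x_M}$ can be defined on one probability space, by performing the resamplings independently given $\omega$.

\smallskip\noindent
2. \textbf{The density at zero is positive.} Apply Proposition \ref{prop:many} at the scale $2^{-n_1}$, and use \eqref{eq:positivity}. We obtain two of the sites, say $x$ and $x'$, such that with $\cG=\cG_x\cap\cG_{x'}$ and $\nu=\nu_{x,x'}$,
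\[
\E\big[\one_\cG\;\nu*k_{n_1}(0)\big]\geq c_* .
\]
By \eqref{eq:cauchy},
\begin{equation}\label{eq:positive}
\E\big[\one_\cG\;\nu*k_{n_*}(0)\big]\geq\tfrac34c_* .
\end{equation}

\smallskip\noindent
3. \textbf{The density at zero is small.} Let $\cE=\cG\cap\{\nu((-\delta,\delta))>0\}$. Since $\cG\subset\cN_x\cap\cN_{x'}$, Proposition \ref{prop:gap} gives $\PP(\cE)\leq(c_*/4C_1)^2$. By \eqref{eq:ui}, the event $\cE$ contributes at most $c_*/4$ to the left side of \eqref{eq:positive}.

On $\cG\setminus\cE$ the measure $\nu$ is supported in $\{|u|\geq\delta\}$, so $\nu*k_{n_*}(0)\leq c_*/4$. The left side of \eqref{eq:positive} is therefore at most $c_*/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cases}]
In case i), \eqref{eq:K} holds with $b=1<d$, and $p_0=d+\frac{2d}{d-1}$. In case ii), it holds for every $b>0$, and $p_0\to d$ as $b\to0$. In case iii), it holds with the given $b$, and $p_0=1+\frac{2b}{1-b}=\frac{1+b}{1-b}$. In each case $K$ is even and summable, so Theorem \ref{thm:main} applies.
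\end{proof}

\end{document}
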